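\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Eg}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}\newcommand{\LP}{\mathcal{LP}}
\newcommand{\tB}{\widetilde B}\newcommand{\can}{\mathbf L}
\newcommand{\sd}{\mathbf t}\newcommand{\bi}{\mathbf i}\newcommand{\bj}{\mathbf j}
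\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\In}{In}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[Triangular bases beyond cluster monomials]
{Monodromy and commutation for triangular bases\\ beyond cluster monomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We relate all elements of the common triangular basis, including the
imaginary ones, to generic modules, for every quiver with a green to red
sequence. The Laurent coefficients of a basis element are the monodromy
invariants in the homology of the nilpotent Quot schemes of a generic
module, taken modulo the radical of the intersection form.

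We prove that two basis elements $q$-commute whenever their degrees are
realized by presentations over a Jacobian algebra with no extensions
between them. No rigidity or reachability is assumed. This applies to the
dual canonical bases of the quantum unipotent subgroups in all symmetric
Kac-Moody types. Finally, we give a criterion for an imaginary basis element
to be computable by mutations and to specialize to a generic cluster
character.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Berenstein and Zelevinsky proposed to understand the dual canonical basis
through its $q$-commuting elements \cite{BZ93}, and cluster algebras grew
out of this proposal. Cluster monomials are now known to belong to the dual
canonical basis \cite{KKKO,Qin17,Qin20}. Qin generalized that basis to the
common triangular basis $\can$ and constructed it for almost all the known
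cluster algebras from Lie theory \cite{Qin24}. Fei and Liu have announced its
existence for all injective-reachable seeds \cite{FL}.

These constructions say little about the elements of $\can$ which are not
cluster monomials, such as the imaginary vectors found by Leclerc
\cite{Lec}. Two questions stand out.
\begin{enumerate}
\item The cluster monomials are the characters of certain rigid modules
\cite{DWZ2}, while the character of a generic non-rigid module usually
differs from the element of $\can$ of the same degree. How is that element
obtained from generic modules?
\item When do two elements of $\can$ $q$-commute?
\end{enumerate}
For acyclic quivers, an answer to (1) is contained in the Fourier transform
arguments of Nakajima \cite{Nak} and Kimura-Qin \cite{KQ}. For cluster
monomials, the answer to (2) is the vanishing of extensions; see
\cite{Cao,CFM} for refinements. Vanishing of generic extensions also implies
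multiplicativity in the dual semicanonical basis \cite{GLS05}, but this is a
different basis.

We answer (1) for all quivers with a green to red sequence. In the same
generality, we show that the vanishing of extensions is sufficient in (2),
for arbitrary basis elements.

\subsection{Main results}

Let $\sd$ be an injective-reachable quantum seed whose principal part is
skew-symmetric. Let $Q$ be its quiver on the set $I$ of unfrozen vertices.
It may have oriented cycles. For $\alpha\in\N^I$, denote
$P^\alpha=\bigoplus_iP_i^{\alpha_i}$, where $P_i$ is the projective module
of the path algebra $\C Q$ at $i$.

Take a degree $g$ and $e\in\N^I$. Put $\alpha_i=[-g_i]_+$ and
$\beta_i=[g_i]_+$ for $i\in I$. Choose $\ell\ge\sum_ie_i$, and let $H$ be the
space of maps $f:P^\beta\to P^\alpha$ whose entries are combinations of
paths of length at most $\ell$. For $f$ in a dense open subset $H^\circ$,
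the variety $Z_f=\Quot_e(\coker f)$ of quotients of dimension $e$ is smooth
of pure dimension $n_f$, or empty. The nilpotent quotients form a projective
subvariety $C_f$. Intersection of cycles in $Z_f$ gives a bilinear form on
$H_*(C_f)$. After shrinking $H^\circ$, the spaces
\[
K^k_{g,e}=H_{n_f-k}(C_f)/(\text{radical of the intersection form})
\]
form local systems on $H^\circ$.

\begin{Thm}\label{thm:monodromy}
For every degree $g$, the sum
\[
\can_g=\sum_{e\in\N^I}\ \sum_{k\in\Z}
\dim\big(K^k_{g,e}\big)^{\pi_1(H^\circ)}\ q^{k/2}\,x^{g+\tB e}
\]
is finite. These elements form the common triangular basis of the quantum
upper cluster algebra $\cU(\sd)$.
\end{Thm}

No potential enters this formula. If $Q$ is acyclic, $K_{g,e}$ is the
cohomology of a smooth projective quiver Grassmannian.

Next, take any potential $W$ on $Q$ whose completed Jacobian algebra $J$ is
finite dimensional. A \emph{presentation of degree $g$} is a map of
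projective $J$-modules $f:P_J^\beta\to P_J^\alpha$ with
$\beta_i-\alpha_i=g_i$ for $i\in I$. Following \cite{DF}, put
\[
E(f,f')=\coker\big(\Hom_J(P_J^\alpha,\coker f')\to
\Hom_J(P_J^\beta,\coker f')\big).
\]
This is $\Hom(f,f'[1])$ in the homotopy category of $J$.

\begin{Thm}\label{thm:commute}
Assume that there are presentations $f,f'$ of degrees $g,h$ with
$E(f,f')=E(f',f)=0$. Then
\[
\can_{rg}*\can_{sh}=q^{rs\lambda(g,h)}\,\can_{sh}*\can_{rg}
\qquad\text{for all }r,s\in\N.
\]
\end{Thm}

For an element $w$ of the Weyl group of a symmetric Kac-Moody algebra, let
$\cC_w$ be the associated category of modules over the preprojective algebra
$\Pi$. Let $\varphi_X$ denote the cluster character of $X\in\cC_w$, see
\cite{GLS12}.

\begin{Cor}\label{cor:lie}
If $X,X'\in\cC_w$ satisfy $\Ext^1_\Pi(X,X')=0$, then the dual canonical
basis elements with the same degrees as $\varphi_X$ and $\varphi_{X'}$
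$q$-commute.
\end{Cor}

Finally, let $Q+g$ denote the quiver obtained by adjoining to $Q$ a new
unfrozen vertex $u$ with $b_{iu}=g_i$ for $i\in I$.

\begin{Thm}\label{thm:adjoin}
Assume that $Q+g$ has a green to red sequence. Let $z$ be its quantum
cluster variable of degree $-f_u$, taken with principal coefficients.

(1) The coefficient of $\can_g$ at $e$ equals the coefficient of $z$ at the
dimension vector $(e,1)$. In particular, $\can_g$ is computed by a finite
sequence of mutations.

(2) At $q^{1/2}=1$, the element $\can_g$ becomes the generic cluster
character of degree $g$ for a very general potential on $Q$.
\end{Thm}

Theorem \ref{thm:adjoin} applies to infinitely many imaginary elements
already in rank $2$, see Example \ref{eg:kronecker}.

\begin{Rem}[What is not proved]
Theorem \ref{thm:commute} answers only one direction of question (2). Its
literal converse fails, since every element commutes with itself, and we do
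not determine the right converse. We do not settle the reachability
conjecture, which predicts that every real basis element is a cluster
monomial. Our arguments need skew-symmetry, so they say nothing about
quantum positivity for skew-symmetrizable seeds. The existence of $\can$ is
obtained along the way without using \cite{FL}, but we do not claim it as
new.
\end{Rem}

\subsection{Strategy}

We treat a degree $g$ as an additional vertex of the quiver. The framed
moduli spaces of the enlarged quiver are smooth, and they are projective over
affine cones. We keep the summands of the direct image which are supported at
the vertex of the cone, as Nakajima does for simple modules \cite{Nak}.

Such a summand survives the vanishing cycle functor of \emph{every} function
which vanishes at the vertex. We use this twice. With the cubic potential of
a mutation, it shows that the construction is independent of the seed. With
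two additional vertices and a potential built from $f$ and $f'$, it shows
that a non-zero commutator produces an extension.

Framed moduli spaces, wall-crossing and vanishing cycles were applied to
cluster variables by Nagao, Efimov and Davison \cite{Nag,Efi,Dav}.
Integration relative to the coarse moduli space is taken from
Meinhardt-Reineke \cite{MR}. The Euler class computation in Proposition
\ref{prop:two-cycle} is that of the shuffle product \cite{KoS}. Related
realizations of simple modules are due to Varagnolo-Vasserot \cite{VV} and
Negu\c t \cite{Neg}.

\subsection{Contents}

Section \ref{sec:prelim} fixes the notation. In Section
\ref{sec:operations}, we study three operations on framed quivers. Section
\ref{sec:basis} contains the proof of Theorem \ref{thm:monodromy}. Theorems
\ref{thm:commute} and \ref{thm:adjoin} are proved in Sections
\ref{sec:commute} and \ref{sec:adjoin}.

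\subsection{Convention}

Varieties are complex, and sheaves and cohomology have complex coefficients.
Direct images are derived. Denote $v=q^{1/2}$ and $[a]_+=\max(a,0)$.
Inequalities between Laurent polynomials are meant coefficientwise. An arrow
$i\to j$ acts by a map $V_i\to V_j$, so that $\Hom(P_i,V)=V_i$. The simple
representation at $i$ is denoted by $S_i$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Seeds and triangular bases}

We follow \cite{BZ05,Qin24}. A seed $\sd$ has a lattice of degrees $M^\circ$
with basis $\{f_i\}$ indexed by the unfrozen and frozen vertices, an
injective map $\tB=(b_{ik}):\Z^I\to M^\circ$, and a skew-symmetric form
$\lambda$. Write $g\cdot e=\sum_{i\in I}g_ie_i$, and let $\epsilon_k$ be the
unit vectors of $\Z^I$. The quantum torus $\LP(\sd)$ satisfies
\begin{equation}\label{eq:torus}
x^g*x^h=v^{\lambda(g,h)}x^{g+h},\qquad \lambda(g,\tB e)=-g\cdot e.
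\end{equation}
If instead $\lambda(g,\tB e)=-d\,g\cdot e$ for an integer $d>0$, one replaces
$v$ by $v^d$ in all the coefficients below. The quiver $Q$ has $[b_{ij}]_+$
arrows $i\to j$. The algebra $\cU(\sd)$ is the intersection of the quantum
tori of all seeds obtained from $\sd$ by mutations.

An element $x^g+\sum_{0\ne e\in\N^I}c_ex^{g+\tB e}$ is \emph{$g$-pointed},
and $c_e$ is its coefficient at $e$. The seed is \emph{injective-reachable}
if some seed $\sd[1]$ has unfrozen cluster variables of degrees $-f_k$,
$k\in I$, modulo frozen degrees. Equivalently, $Q$ has a green to red
sequence. This property is preserved by mutations.

A basis $\{\can_g\}$ of $\cU(\sd)$ by bar-invariant $g$-pointed elements is
\emph{triangular with respect to $\sd$} if it contains the cluster monomials
of $\sd$ and $\sd[1]$ and, for every vertex $i$,
\[
v^{-\lambda(f_i,g)}x_i*\can_g\in\can_{g+f_i}
+\sum_{0\neq\gamma\in\N^I}v^{-1}\Z[v^{-1}]\,\can_{g+f_i+\tB\gamma}.
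\]
Such a basis is unique. It is the \emph{common triangular basis} if it is
triangular with respect to every seed.

\begin{Thm}[{\cite[Theorem 4.3.1]{Qin19}}]\label{thm:qin}
Let $\sd$ be injective-reachable. Take elements $z_g\in\cU(\sd)$ for
$g\in M^\circ$. Assume that, in every seed, $z_g$ is pointed at the tropical
transform of $g$. Then $\{z_g\}$ is a basis of $\cU(\sd)$.
\end{Thm}

\subsection{Punctual summands}

Let $\pi:M\to Y$ be a projective morphism, with $M$ smooth of pure dimension
$n$. Fix a point $0\in Y$ with skyscraper sheaf $\delta_0$, and put
$C=\pi^{-1}(0)$. By the decomposition theorem, $\pi_*\C_M[n]$ is a direct
sum of shifted simple perverse sheaves. Define
\[
p(M,C)=\sum_k\big(\text{multiplicity of }\delta_0[-k]\text{ in }
\pi_*\C_M[n]\big)\,v^k\in\N[v^{\pm1}].
\]

\begin{Lem}\label{lem:form}
The coefficient of $v^k$ in $p(M,C)$ is the rank of the intersection form
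$H_{n-k}(C)\times H_{n+k}(C)\to\C$. Hence $p(M,C)$ depends only on the pair
$(M,C)$, and it is invariant under $v\mapsto v^{-1}$.
\end{Lem}

\begin{proof}
This is standard, see \cite{dCM}. The form is the natural map
$H^{n+k}_C(M)\to H^{n+k}(C)$ from the costalk to the stalk at $0$. It is the
identity on $\delta_0$. It vanishes on any other simple perverse sheaf, whose
costalk lies in positive degrees and whose stalk lies in negative degrees.
\end{proof}

\begin{Lem}\label{lem:survive}
Let $w$ be a regular function on $Y$ with $w(0)=0$.

(1) If $p(M,C)\ne0$, then $w\circ\pi$ has a critical point on $C$.

(2) Assume that $w\circ\pi=\langle s,s'\rangle$ for a transversal section
$(s,s')$ of a vector bundle $\cE\oplus\cE^*$, with zero locus $M'$. Then
$p(M',C\cap M')\ge p(M,C)$.
\end{Lem}

\begin{proof}
The perverse vanishing cycle functor $\phi$ commutes with proper direct
images, and $\phi_w\delta_0=\delta_0$. So the punctual summands of
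$\pi_*\C_M[n]$ are also summands of $\pi_*\phi_{w\circ\pi}\C_M[n]$. The
complex $\phi_{w\circ\pi}\C_M[n]$ is supported on the critical locus, which
gives (1). In (2), it equals $\C_{M'}[\dim M']$: the function is Morse-Bott
along $M'$, and the sign local system is trivial because the Hessian is a
hyperbolic form.
\end{proof}

\subsection{Framed moduli spaces}

In this subsection, $Q$ is any finite quiver without loops on a vertex set
$I$. We allow $2$-cycles. A \emph{framed quiver} $Q^\sharp$ is obtained by
adding a vertex $\infty$, with $\alpha_i$ arrows $\infty\to i$ and $\beta_i$
arrows $i\to\infty$. A representation is \emph{framed} if $V_\infty=\C$ and
\emph{unframed} if $V_\infty=0$. Let $R$ be the space of framed
representations of dimension $e\in\N^I$ on $I$. The group
$G=\prod_i\GL(e_i)$ acts on $R$.

We use three torsion pairs $(\cT_\sigma,\cF_\sigma)$ of unframed
representations, given by $\cT_+=0$, by $\cF_-=0$, and by
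$\cT_k=\operatorname{add}S_k$ for $k\in I$. A framed representation is
\emph{$\sigma$-stable} if it has no non-zero subrepresentation in
$\cT_\sigma$ and no non-zero quotient in $\cF_\sigma$. Explicitly:
\begin{itemize}
\item[$(+)$] $V$ is generated by $V_\infty$;
\item[$(-)$] every non-zero subrepresentation contains $V_\infty$;
\item[$(k)$] $S_k$ is not a subrepresentation, and $V_\infty$ generates $V_i$
for all $i\ne k$.
\end{itemize}
Each is the stability condition of a character of $G$ with no strictly
semistable points. By \cite{King}, the moduli space $\cM^\sigma(e)$ of stable
representations is smooth, $G$ acts freely on the stable locus, and the map
\[
\pi:\cM^\sigma(e)\to\cM_0(e):=R/\!\!/G
\]
is projective. The points of $\cM_0(e)$ are the semisimple representations,
and its coordinate ring is generated by the traces of cycles \cite{LP}. The
fibre $\cC^\sigma(e)=\pi^{-1}(0)$ consists of the nilpotent stable
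representations. Write $\cN_0(e)$ for the affine quotient of the space of
unframed representations, and put
\[
p^\sigma(Q^\sharp,e)=p\big(\cM^\sigma(e),\cC^\sigma(e)\big).
\]

\begin{Lem}\label{lem:pure}
We have $H^*(\cM^\sigma(e))=H^*(\cC^\sigma(e))$. This ring is pure and is
generated by the Chern classes of the tautological bundles $V_i$.
\end{Lem}

\begin{proof}
Scaling all arrows contracts $\cM_0(e)$ to $0$ and $\pi$ is proper, which
gives the equality. One side is the cohomology of a smooth variety and the
other of a projective variety, so it is pure. The lowest weight part of the
cohomology of an open subset of a smooth variety is in the image of the
restriction map \cite{Del}. Apply this to the open inclusion
$\cM^\sigma(e)\subset[R/G]$, approximating the stack by varieties.
\end{proof}

\section{Operations on framed quivers}\label{sec:operations}

\subsection{Cancelling $2$-cycles}

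\begin{Prop}\label{prop:two-cycle}
Let $Q_1^\sharp$ be obtained from $Q^\sharp$ by adding a pair of opposite
arrows between distinct vertices $i,j\in I\sqcup\{\infty\}$. Then
$p^\sigma(Q_1^\sharp,e)=p^\sigma(Q^\sharp,e)$.
\end{Prop}

\begin{proof}
Omit $\sigma$ and $e$ from the notation, and mark the objects attached to
$Q_1^\sharp$ by the subscript $1$. Fix ordered bases of the spaces $V_l$.
They give a maximal torus $T$ and a Borel subgroup $B_G$ of $G$.

Let $\bi$ be a word in which each $l\in I$ occurs $e_l$ times and $\infty$
occurs once. It defines a complete coordinate flag. Let $R_\bi\subset R$ be
the subspace of the representations which preserve this flag, and put
$Y_\bi=R_\bi^{\mathrm{st}}/B_G$. This variety is smooth. It is projective,
because it is closed in a flag bundle over $\cC$. The maps
$\rho_\bi:Y_\bi\to\cC$ are jointly surjective. Since $H^*(\cC)$ is pure, it
injects into $\bigoplus_\bi H^*(Y_\bi)$ by \cite{Del}. As in Lemma
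\ref{lem:pure}, the ring $H_T^*$ surjects onto $H^*(Y_\bi)$. Thus $H_*(\cC)$
is spanned by the classes
\[
[\bi,\xi]=\rho_{\bi*}\big(\xi\cap[Y_\bi]\big),\qquad\xi\in H^*_T.
\]
Let $\partial:H_T^*\to H_G^*$ be the integration along $G/B_G$, which is
$H^*_G$-linear. The image of $[\bj,\eta]$ in $H^*(\cM)$ is the restriction of
$\partial(\eta\eu(R/R_\bj))$. Therefore
\begin{equation}\label{eq:gram}
[\bi,\xi]\cdot[\bj,\eta]=\int_{Y_\bi}\xi\,
\partial\big(\eta\eu(R/R_\bj)\big).
\end{equation}

We have $R_1=R\oplus D\oplus D^*$ with $D=\Hom(V_i,V_j)$. Each pair of basis
vectors of $V_i$ and $V_j$ gives two weight lines of $D\oplus D^*$ with
opposite weights, and exactly one of them lies in $R_{1,\bi}$. Hence
\[
\eu(R_{1,\bi}/R_\bi)=\pm\eu(D),\qquad
\eu(R_1/R_{1,\bj})=\pm\eu(D)\eu(R/R_\bj),
\]
where the signs depend only on $\bi$ and on $\bj$ respectively. The class
$\eu(D)$ lies in $H_G^*$. Moreover, $Y_\bi\subset Y_{1,\bi}$ is the zero locus
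of a transversal section of the bundle associated with $R_{1,\bi}/R_\bi$. So
\eqref{eq:gram} for $Q_1^\sharp$ becomes
\[
\pm\int_{Y_{1,\bi}}\xi\eu(D)\,\partial\big(\eta\eu(R/R_\bj)\big)
=\pm\int_{Y_\bi}\xi\,\partial\big(\eta\eu(R/R_\bj)\big).
\]
The two Gram matrices therefore agree up to the signs of rows and columns.
The gradings agree too, since the dimensions of $\cM$ and $Y_\bi$ increase by
$2\dim D$ and $\dim D$. Apply Lemma \ref{lem:form}.
\end{proof}

\begin{Def}\label{def:L}
Let $Q$ be the quiver of a seed and $g\in M^\circ$. Choose any framing with
$\beta_i-\alpha_i=g_i$ for $i\in I$, and define the formal series
\[
L^\sigma_g=\sum_{e\in\N^I}p^\sigma_g(e)\,x^{g+\tB e},\qquad
p^\sigma_g(e)=p^\sigma(Q^\sharp,e).
\]
It does not depend on the framing, by Proposition \ref{prop:two-cycle}. We
write $L_g=L^+_g$ and $p_g=p_g^+$.
\end{Def}

The series $L_g$ is $g$-pointed and bar-invariant. If $g_i\ge0$ for all
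$i\in I$, we can take $\alpha=0$, so $L_g=x^g$.

\subsection{Changing the stability}

Let $\Gamma$ be any finite quiver with Euler form $\chi$. Let $\mathfrak M_d$
be the stack of its representations of dimension $d$, and let $N_d$ be the
affine quotient. We use the motivic Hall algebra
$\prod_dK(\mathrm{St}/\mathfrak M_d)$ of \cite{Bri}, with the quotient written
as the \emph{left} factor.

For a morphism of varieties $\rho:Z\to N_d$, take the class of $\rho_!\Q$ in
the Grothendieck group of mixed Hodge modules on $N_d$. Keep the simple
constituents supported at $0$, and send a Hodge structure of weight $k$ to
$(-v)^k$ times its dimension. Denote the result by $\varepsilon(Z)$. It is
additive, and $\varepsilon(Z\times\mathbb A^1)=v^2\varepsilon(Z)$. So it
extends to stacks with affine stabilizers, with values in $\Q(v)$. Define
\[
\int[Z\to\mathfrak M_d]=v^{\chi(d,d)}\varepsilon(Z)\,Y^d,\qquad
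Y^dY^{d'}=v^{\chi(d',d)-\chi(d,d')}Y^{d+d'}.
\]

\begin{Lem}\label{lem:integration}
The map $\int$ is a ring homomorphism.
\end{Lem}

\begin{proof}
It suffices to multiply the classes of varieties $Z\to\mathfrak M_d$ and
$Z'\to\mathfrak M_{d'}$. Their Hall product is piecewise a bundle over
$Z\times Z'$ with fibres $[\Ext^1/\Hom]$, of dimension $-\chi(d,d')$. Its map
to $N_{d+d'}$ factors through the direct sum map
$\oplus:N_d\times N_{d'}\to N_{d+d'}$. This map is finite \cite{MR}, and the
preimage of $0$ is $(0,0)$. A finite direct image of an intersection complex
of positive dimensional support has no constituent supported at a point.
Hence the value of $\varepsilon$ on the product is
$v^{-2\chi(d,d')}\varepsilon(Z)\varepsilon(Z')$, as required.
\end{proof}

For $\Gamma=Q^\sharp$, put $L^\sigma=\sum_ep^\sigma(Q^\sharp,e)Y^{(e,1)}$. The
stack of stable representations is $\cM^\sigma(e)\times B\mathbb G_m$, and
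$\chi((e,1),(e,1))=1-n$ with $n=\dim\cM^\sigma(e)$. Purity of the direct
image gives $\varepsilon(\cM^\sigma(e))=v^np^\sigma(Q^\sharp,e)$. So the
integral of the $\sigma$-stable locus is $L^\sigma/(v-v^{-1})$. Denote by $A$
the integral of all unframed representations, and by $T_\sigma$ the integral
of $\cT_\sigma$.

\begin{Prop}\label{prop:wall}
The integral of all framed representations is $AL^+/(v-v^{-1})$. Moreover,
$L^\sigma=T_\sigma L^+T_\sigma^{-1}$. In particular, $L^-A=AL^+$.
\end{Prop}

\begin{proof}
Let $V$ be framed. Let $U$ be its largest subrepresentation in $\cT_\sigma$,
and let $V/U'$ be its largest quotient in $\cF_\sigma$. Then $U\subset U'$
and $U'/U$ is $\sigma$-stable, and this is the only filtration with these
three properties. Let $F_\sigma$ be the integral of $\cF_\sigma$. The integral
of all framed representations is then $F_\sigma L^\sigma T_\sigma/(v-v^{-1})$
for every $\sigma$. Now use $F_\sigma T_\sigma=A$ and $T_+=1$.
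\end{proof}

For the quiver of a seed, \eqref{eq:torus} shows that these identities remain
valid after the substitution $Y^{(e,0)}\mapsto x^{\tB e}$,
$Y^{(e,1)}\mapsto x^{g+\tB e}$.

\subsection{Mutations}

Let $\sd'=\mu_k\sd$, and mark its data by a prime. Identify its lattice of
degrees with $M^\circ$ by
\[
f_k'=-f_k+\sum_j[-b_{jk}]_+f_j,\qquad f_i'=f_i\quad(i\ne k).
\]
Then $\lambda'=\lambda$, $\tB'\epsilon_k=-\tB\epsilon_k$, and
$\tB'\epsilon_j=\tB\epsilon_j+[b_{kj}]_+\tB\epsilon_k$ for $j\ne k$. The
tropical transform of $g$ is $g'=g+[g_k]_+\tB\epsilon_k$. Consequently,
$g'+\tB'e'=g+\tB e$ when
\[
e_k'=[g_k]_++\sum_{j\in I}[b_{kj}]_+e_j-e_k,\qquad e_j'=e_j\quad(j\ne k).
\]

\begin{Prop}\label{prop:mutation}
We have $p^k_g(e)=p'_{g'}(e')$, where both sides are zero for dimension
vectors with a negative entry. That is, $L^k_g=L'_{g'}$ under the above
identification.
\end{Prop}

\begin{proof}
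Choose the framed quivers $Q^\sharp$ and $Q'^\sharp$ without $2$-cycles. They
are related by the quiver mutation at $k$. In $Q^\sharp$, put
\[
\In=\bigoplus_{i\to k}V_i,\qquad\Out=\bigoplus_{k\to j}V_j,
\]
where $i$ and $j$ may be $\infty$. Then $\dim\Out=e_k+e'_k$. Condition $(k)$
forces $V_k$ to embed into $\Out$, and condition $(+)$ for $Q'^\sharp$ forces
$V_k'$ to be a quotient of $\Out$. So we may assume $e_k,e_k'\ge0$.

Let $\widetilde Q$ be the premutation of $Q^\sharp$: reverse the arrows at $k$
and add a composite arrow for each path $i\to k\to j$. It has no loops and
differs from $Q'^\sharp$ by $2$-cycles. Apart from the unchanged arrows, a
representation of $\widetilde Q$ consists of maps
\[
c:\Out\to V_k',\qquad r:V_k'\to\In,\qquad m:\In\to\Out.
\]
On the moduli space for $(+)$, the map $c$ is surjective. So $(cm,r)$ is a
transversal section of $\Hom(\In,V_k')\oplus\Hom(V_k',\In)$, and the pairing
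of its two components is the invariant function $\Tr(rcm)$. On its zero
locus, $m$ maps into $V_k:=\ker c\subset\Out$, which gives a representation of
$Q^\sharp$. Stability says that $V_\infty$ generates all $V_i$ with $i\ne k$.
Thus the zero locus is $\cM^k(e)$. The nilpotent loci correspond, as one sees
from the traces of cycles. Lemma \ref{lem:survive}(2) and Proposition
\ref{prop:two-cycle} give
\[
p^k_g(e)\ge p^+(\widetilde Q,e')=p'_{g'}(e').
\]

For the reverse inequality, take the premutation $\widetilde Q'$ of
$Q'^\sharp$, with maps
\[
\iota:V_k\to\Out,\qquad s:\In\to V_k,\qquad m':\Out\to\In.
\]
On the moduli space for $(k)$, the map $\iota$ is injective. So $(m'\iota,s)$
is a transversal section, whose components pair to $\Tr(m'\iota s)$. On its
zero locus, $m'$ factors through $V_k':=\coker\iota$. This identifies the
zero locus with the moduli space of $Q'^\sharp$ for $(+)$. As before,
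$p'_{g'}(e')\ge p^k(\widetilde Q',e)=p^k_g(e)$.
\end{proof}

\begin{Cor}\label{cor:mutation}
If $L'_{g'}$ is a finite sum, then $L_g$ is the expansion in $\sd$ of the
element $L'_{g'}\in\LP(\sd')$. If $g$ is the degree of a localized cluster
monomial, then $L_g$ is that cluster monomial.
\end{Cor}

\begin{proof}
Put $y=x^{\tB\epsilon_k}$. Then $T_k=\mathbb E(y)$, where
\[
\mathbb E(y)=\sum_{n\ge0}\frac{v^ny^n}{\prod_{j=1}^n(v^{2j}-1)},\qquad
\mathbb E(v^2y)=(1+vy)\mathbb E(y).
\]
Since $\mathbb E(y)*x^m=x^m*\mathbb E(v^{2m_k}y)$, conjugation by $T_k$ fixes
$x_i$ for $i\ne k$. It sends the mutated variable
$x^{f_k'}+x^{f_k'+\tB\epsilon_k}$ to $x^{f_k'}$. So it sends the expansion in
$\sd$ of an element of $\LP(\sd')$ to its expansion in $\sd'$. The first
claim now follows from Propositions \ref{prop:wall} and \ref{prop:mutation}.
The second claim holds in a seed containing the cluster monomial. It follows
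in all seeds by induction, using the quantum Laurent phenomenon.
\end{proof}

\section{Triangular bases and monodromy}\label{sec:basis}

\subsection{Triangularity}

\begin{Prop}\label{prop:triangular}
For $k\in I$, we have
\[
v^{-\lambda(f_k,g)}x_k*L_g=L_{g+f_k}+\sum_{0\ne\gamma\in\N^I}
c_\gamma\,L_{g+f_k+\tB\gamma},\qquad c_\gamma\in v^{-1}\N[v^{-1}].
\]
\end{Prop}

\begin{proof}
Fix a framing for $g$. Adding one arrow $k\to\infty$ gives a framing for
$g+f_k$, whose spaces we mark by a hat. We use the stability $(+)$. The space
$\widehat\cM(e)$ is a vector bundle of rank $e_k$ over $\cM(e)$. Let
$i:\cM_0(e)\to\widehat\cM_0(e)$ be the closed embedding where the new arrow
vanishes. Suppose that a representation is generated by $V_\infty$ and that
all cycles through the new arrow act by zero on $V_\infty$. Then the new arrow
is zero. So $\widehat\pi^{-1}(\cM_0(e))=\cM(e)$. Put
$\mathcal K=\widehat\pi_*\C[\dim\widehat\cM(e)]$. By base change,
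\begin{equation}\label{eq:restrict}
v^{-e_k}p_g(e)=\text{graded multiplicity of }\delta_0\text{ in }i^*\mathcal K.
\end{equation}
The left hand side is the coefficient at $e$ of
$v^{-\lambda(f_k,g)}x_k*L_g$.

A point of $\widehat\cM_0(e)$ has the form $S\oplus N$, where $S$ is simple
and framed of some dimension $\gamma\le e$, and $N$ is semisimple and
unframed. The Luna strata are therefore the products
$\widehat\cM^s(\gamma)\times\Sigma$. Here
$\widehat\cM^s(\gamma)\subset\widehat\cM_0(\gamma)$ is the open set of simple
representations, and $\Sigma$ is a Luna stratum of $\cN_0(e-\gamma)$. By
Luna's slice theorem \cite{LP,MR}, the map $\widehat\pi$ is \'etale locally
the corresponding map for the Ext-quiver of the point. In particular,
$\mathcal K$ is locally constant along the strata. Its simple summands thus
have the form
\begin{equation}\label{eq:summand}
\oplus_*\big(\IC(\widehat\cM_0(\gamma),\cL_1)\boxtimes
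\IC(\overline\Sigma,\cL_2)\big).
\end{equation}
The functor $i^*$ acts only on the first factor. If $\dim\Sigma>0$, the result
has no constituent supported at a point, because $\oplus$ is finite. The only
stratum of dimension zero is $\Sigma=\{0\}$. So only the summands with
$\Sigma=\{0\}$ contribute to \eqref{eq:restrict}.

Consider the point $S\oplus\bigoplus_jS_j^{e_j-\gamma_j}$. Its Ext-quiver
consists of $Q$, a framing vertex for $S$, and loops at the framing vertex.
The loops give the directions along the stratum. The framing
$(\alpha',\beta')$ satisfies
\[
\beta_j'-\alpha_j'=\chi(S,S_j)-\chi(S_j,S)=(g+f_k+\tB\gamma)_j,
\]
and the induced stability is again $(+)$. Hence the graded rank of the sum of
the local systems $\cL_1$ on this stratum is $p_{g+f_k+\tB\gamma}(e-\gamma)$.
These local systems are constant. Indeed, by Lemma \ref{lem:pure} for the
Ext-quiver, the cohomology of the fibre is generated by Chern classes, and
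these are restrictions of the Chern classes of the bundles $V_j$ on
$\widehat\cM(e)$.

Let $c_\gamma$ be the graded multiplicity of $\delta_0$ in
$i^*\IC(\widehat\cM_0(\gamma))$ if $\widehat\cM^s(\gamma)\ne\emptyset$, and
zero otherwise. This complex is pure, hence semisimple, because scaling the
new arrow contracts $\widehat\cM_0(\gamma)$ onto $\cM_0(\gamma)$ \cite{Bra}.
We have shown that
\[
v^{-e_k}p_g(e)=\sum_{\gamma\le e}c_\gamma\,p_{g+f_k+\tB\gamma}(e-\gamma).
\]
Clearly $c_0=1$. Let $\gamma\ne0$ with $\widehat\cM^s(\gamma)\ne\emptyset$, so
that $\dim\widehat\cM_0(\gamma)>0$. If $\cM_0(\gamma)=\widehat\cM_0(\gamma)$,
then $c_\gamma=0$. Otherwise, $i^*\IC$ is the restriction of an intersection
complex to a proper closed subset of its support. It lies in perverse degrees
at most $-1$, so $c_\gamma\in v^{-1}\N[v^{-1}]$.
\end{proof}

\begin{Thm}\label{thm:basis}
If $\sd$ is injective-reachable, then $\{L_g\}$ is the common triangular
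basis of $\cU(\sd)$.
\end{Thm}

\begin{proof}
If $g_i\le0$ for all $i\in I$, then $g$ is the degree of a localized cluster
monomial of $\sd[1]$. So $L_g$ is a finite sum, by Corollary
\ref{cor:mutation}. All the terms in Proposition \ref{prop:triangular} are
nonnegative. Hence, if $L_g$ is finite, then $L_{g+f_k}$ is finite and only
finitely many $c_\gamma$ are non-zero. Thus every $L_g$ is finite, and the
same holds in every seed.

By Corollary \ref{cor:mutation}, the element $L_g$ lies in $\cU(\sd)$. In
every seed, its expansion is the series of Definition \ref{def:L} for the
tropical transform of $g$. So $\{L_g\}$ is a basis by Theorem \ref{thm:qin}.
It is bar-invariant, contains all cluster monomials, and is stable under
normalized multiplication by frozen variables. Proposition
\ref{prop:triangular} gives the triangularity in every seed.
\end{proof}

\subsection{Monodromy invariants}

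\begin{proof}[Proof of Theorem \ref{thm:monodromy}]
By Theorem \ref{thm:basis}, it suffices to show that $p_g(e)$ is the graded
dimension of the invariants of $K_{g,e}$.

Put $\cN=\Quot_e(P^\alpha)$. This is the moduli space for $(+)$ with framing
$(\alpha,0)$, and it is projective over $\cN_0=\cN_0(e)$. Let $\cE$ be the
vector bundle on $\cN$ whose fibre at $a:P^\alpha\twoheadrightarrow V$ is
$\Hom(P^\beta,V)$. Then $\cM^+(e)$ is the total space of $\cE^*$. The
representation $V$ is spanned by the images of the generators under paths of
length at most $\ell$. So the evaluation map
\[
\cN\times H\to\cE,\qquad(a,f)\mapsto a\circ f,
\]
is surjective. Its kernel $\cZ$ is a subbundle of $\cN\times H$, and the fibre
of $\cZ\to H$ over $f$ is $Z_f$. In particular, $Z_f$ is smooth for generic
$f$.

The map $\rho:\cZ\to\cN_0\times H$ is projective. Decompose
$\mathcal G=\rho_*\C[\dim\cZ]$ into shifted simple perverse sheaves. For $f$
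in a dense open set $H^\circ$, the slice $\cN_0\times\{f\}$ is transversal to
a stratification adapted to $\mathcal G$. Each summand then restricts, up to
the shift by $\dim H$, to an intersection complex on the slice of its support.
After shrinking $H^\circ$, the only summands whose restriction contains
$\delta_0$ are those with support $\{0\}\times H$. By the proof of Lemma
\ref{lem:form}, applied along $\{0\}\times H^\circ$, the sum of these
summands is
\[
\bigoplus_k\delta_0\boxtimes\IC(H,K^k_{g,e})[-k].
\]
Thus $K^k_{g,e}$ is semisimple. The dimension of its invariants is the
multiplicity of $\delta_0\boxtimes\C_H[\dim H-k]$ in $\mathcal G$.

Apply the Fourier-Sato transform in the variable $f$ \cite{KaS}, normalized to
preserve perverse sheaves. It is an equivalence and commutes with the direct
image along $\cN\to\cN_0$. It exchanges the constant perverse sheaves on a
subbundle and on its annihilator. The annihilator of $\cZ$ is
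$\cE^*=\cM^+(e)$. Hence the above multiplicity equals the multiplicity of
$\delta_{(0,0)}[-k]$ in the direct image of $\C[\dim\cM^+(e)]$ under the
projective map $\cM^+(e)\to\cN_0\times H^*$. The fibre over $(0,0)$ consists
of the representations which are nilpotent on $Q$ and whose arrows into
$\infty$ vanish. This is $\cC^+(e)$. By Lemma \ref{lem:form}, the
multiplicity is the coefficient of $v^k$ in $p_g(e)$.
\end{proof}

\begin{Eg}
Let $Q$ be $1\rightrightarrows2$ and $g=-2f_1+2f_2$. A generic $\coker f$ is
the sum of two distinct modules of dimension $(1,1)$. For $e=(1,1)$, the
variety $Z_f$ consists of two points, which the monodromy exchanges. So the
coefficient of $\can_g$ is $1$, while that of the generic character is $2$.

Let $Q$ be the oriented $3$-cycle, $g=-f_1$ and $e=(1,1,1)$. Then
$Z_f=\mathbb A^1$ and $C_f$ is a point. The intersection form vanishes, so the
coefficient is $0$. Here the radical does the work of the Jacobian relations.
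\end{Eg}

\section{Applications: commutation}\label{sec:commute}

\subsection{A formula for the commutator}

Choose framings $(\alpha,\beta)$ for $g$ and $(\alpha',\beta')$ for $h$. Let
$Q^u$ be the quiver $Q$ with a vertex $u$ attached by $(\alpha,\beta)$. We
regard $u$ as an ordinary vertex. Attach $\infty$ to $Q^u$ by
$(\alpha',\beta')$, with no arrows between $u$ and $\infty$, and call the
result $\Gamma$. For the dimension vectors $(e,1)$ of $Q^u$, put
\[
\Phi^\pm=\sum_{e\in\N^I}p^\pm\big(\Gamma,(e,1)\big)\,Y^{(e,1,1)}.
\]

\begin{Lem}\label{lem:commutator}
If $\Phi^+=\Phi^-=0$, then $\can_g*\can_h=q^{\lambda(g,h)}\can_h*\can_g$.
\end{Lem}

\begin{proof}
Work in the quantum torus of $\Gamma$. Put $G=\sum_ep_g(e)Y^{(e,1,0)}$ and
$L^\pm=\sum_ep^\pm_h(e)Y^{(e,0,1)}$. Let $A$ be the integral of all
representations of $Q$. We compute modulo the terms of dimension at least $2$
at $u$. By Proposition \ref{prop:wall}, the integral of all representations of
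$Q^u$ is $A+AG/(v-v^{-1})$. The same proposition, applied to $Q^u$ framed by
$\infty$, gives
\[
(L^-+\Phi^-)\Big(A+\frac{AG}{v-v^{-1}}\Big)
=\Big(A+\frac{AG}{v-v^{-1}}\Big)(L^++\Phi^+).
\]
Compare the terms of dimension $1$ at $u$, and use $L^-A=AL^+$. We obtain
\[
L^+G-GL^+=(v-v^{-1})\big(\Phi^+-A^{-1}\Phi^-A\big).
\]
So $G$ and $L^+$ commute. The claim follows because, by \eqref{eq:torus},
\[
Y^{(e,1,0)}Y^{(e',0,1)}
=v^{\lambda(g+\tB e,\,h+\tB e')-\lambda(g,h)}\,Y^{(e+e',1,1)}.\qedhere
\]
\end{proof}

\subsection{From commutators to extensions}

Let $f:P_J^\beta\to P_J^\alpha$ and $f':P_J^{\beta'}\to P_J^{\alpha'}$ be
presentations of degrees $g$ and $h$.

\begin{Prop}\label{prop:extension}
If $\Phi^+\ne0$, then $E(f,f')\ne0$. If $\Phi^-\ne0$, then $E(f',f)\ne0$.
\end{Prop}

\begin{proof}
Lift the entries of $f$ and $f'$ to the path algebra. For a representation $V$
of $Q$, write $V(f):\Hom(P^\alpha,V)\to\Hom(P^\beta,V)$ for the induced map. A
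representation of $\Gamma$ of dimension $(e,1,1)$ consists of such a $V$
together with
\[
a\in\Hom(P^\alpha,V),\quad b\in\Hom(P^\beta,V)^*,\qquad
a'\in\Hom(P^{\alpha'},V),\quad b'\in\Hom(P^{\beta'},V)^*.
\]
Here $a$ and $b$ record the arrows out of and into $u$, while $a'$ and $b'$
record those out of and into $\infty$.

Assume $p^\pm(\Gamma,(e,1))\ne0$. Truncate $W$ at a length so large that its
cyclic derivatives are unchanged on nilpotent representations of dimension
$e$. Consider the invariant function
\[
w=\Tr W+\langle b,V(f)a\rangle+\langle b',V(f')a'\rangle.
\]
By Lemma \ref{lem:survive}(1), there is a nilpotent stable representation at
which $dw=0$. The derivatives in $b,b',a,a'$ give
\begin{equation}\label{eq:critical}
V(f)a=0,\qquad V(f')a'=0,\qquad b\circ V(f)=0,\qquad b'\circ V(f')=0.
\end{equation}
Let $U\subset V$ be the image of $a$. Cycles act by zero on the
one-dimensional space $V_u$, so $b$ vanishes on $\Hom(P^\beta,U)$. For an
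arrow $x$ of $Q$, the derivative in $x$ gives
\begin{equation}\label{eq:relation}
(\partial_xW)(V)+\Theta_x+\Theta'_x=0.
\end{equation}
Here $\Theta_x$ is a combination of maps which follow a path of $Q$, then an
arrow into $u$, an arrow out of $u$, and another path of $Q$. So $\Theta_x$
has image in $U$ and vanishes on $U$. The term $\Theta_x'$ has the same form
with $\infty$ in place of $u$. It vanishes if $a'=0$ or $b'=0$.

\emph{Case $(+)$.} The representation is nilpotent and generated by
$V_\infty$, so $b'=0$. Put $N=V/U$. By \eqref{eq:relation}, it is a nilpotent
representation satisfying the Jacobian relations, hence a $J$-module. Every
path which passes through $u$ and ends in $Q$ has image in $U$, so $a'$
generates $N$. By \eqref{eq:critical}, $N$ is a quotient of $\coker f'$. We
have $b\ne0$, because $V_\infty$ generates $V_u$ and there is no arrow
$\infty\to u$. Thus $b$ descends to a non-zero functional on
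$\Hom(P^\beta,N)$ which kills the image of $N(f)$. So $\coker N(f)\ne0$. This
cokernel is a quotient of $E(f,f')$.

\emph{Case $(-)$.} By nilpotency, the subrepresentation generated by the image
of $a'$ does not contain $V_\infty$. So $a'=0$. By \eqref{eq:relation}, $U$ is
a $J$-module, and by \eqref{eq:critical} it is a quotient of $\coker f$. The
subrepresentation generated by $V_u$ contains $V_\infty$, and there is no
arrow $u\to\infty$. So $b'$ is non-zero on $\Hom(P^{\beta'},U)$, and it kills
the image of $U(f')$. Hence $\coker U(f')\ne0$. This cokernel is a quotient of
$E(f',f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:commute}]
The presentations $f^{\oplus r}$ and $f'^{\oplus s}$ have degrees $rg$ and
$sh$, and they satisfy the same hypothesis. Apply Proposition
\ref{prop:extension} and Lemma \ref{lem:commutator} to them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lie}]
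Take the seed of a reduced word of $w$. It is injective-reachable, and its
common triangular basis is the localized dual canonical basis up to powers of
$v$ \cite{Qin20}. The stable endomorphism algebra of the corresponding cluster
tilting object is a finite dimensional Jacobian algebra \cite{BIRS}. The
modules $X$ and $X'$ determine presentations $f$ and $f'$ over it, whose
degrees are those of $\varphi_X$ and $\varphi_{X'}$, and
\[
\dim\Ext^1_\Pi(X,X')=\dim E(f,f')+\dim E(f',f),
\]
see \cite{GLS12,Pla}. Apply Theorem \ref{thm:commute}.
\end{proof}

\begin{Rem}
Theorem \ref{thm:commute} allows $g=h$ with $f\not\cong f'$. So if two
independent generic presentations of degree $g$ have no extensions, then all
the elements $\can_{rg}$, $r\in\N$, commute, even when no presentation of
degree $g$ is rigid.
\end{Rem}

\section{Applications: imaginary elements from mutations}\label{sec:adjoin}

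\begin{proof}[Proof of Theorem \ref{thm:adjoin}]
(1) By Corollary \ref{cor:mutation}, $z$ is the series $L_{-f_u}$ of the
quiver $Q+g$. Frame $Q+g$ by a single arrow $\infty\to u$. In a representation
generated by $V_\infty$ with $\dim V_u=1$, this arrow is an isomorphism. So the
moduli space of dimension $(e,1)$ is the moduli space $\cM^+(e)$ of $Q$ framed
by $u$. The nilpotent loci agree as well. The coefficient of $z$ at $(e,1)$ is
therefore $p_g(e)$.

(2) A very general potential $\widetilde W$ on $Q+g$ is non-degenerate
\cite{DWZ1}. Sort its terms by the number of times that they pass through $u$:
\[
\widetilde W=W+\langle b,fa\rangle+
(\text{terms passing through $u$ at least twice}).
\]
Here $W$ is a very general potential on $Q$, and $f$ gives a general
presentation of degree $g$ over its Jacobian algebra. The representation which
\cite{DWZ2} attaches to $z$ is, after dualizing, the projective module
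$\widetilde P_u$ of the Jacobian algebra of $\widetilde W$; see also
\cite{Nag}. Thus, at $v=1$, the coefficient of $z$ at $(e,1)$ is the Euler
characteristic of $\Quot_{(e,1)}(\widetilde P_u)$.

Such a quotient is nilpotent and generated by the one-dimensional space $V_u$.
So $b=0$. The Jacobian relations of $\widetilde W$ then reduce to those of $W$
together with $V(f)a=0$. Hence
$\Quot_{(e,1)}(\widetilde P_u)=\Quot_e(\coker f)$, where the cokernel is taken
over the Jacobian algebra of $W$. The Euler characteristics of these varieties
are the coefficients of the generic cluster character \cite{Pla}.
\end{proof}

\begin{Eg}\label{eg:kronecker}
Let $Q$ have $r\ge3$ arrows $1\to2$, and take $g=-sf_1+tf_2$ with $s,t>0$.
Then $g$ is not the degree of a cluster monomial if $s^2+t^2-rst\le0$. The
quiver $Q+g$ is an oriented triangle with multiplicities $r,s,t$. It is
mutation equivalent to an acyclic quiver if $r^2+s^2+t^2-rst>4$ \cite{BBH}, and
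in that case it has a green to red sequence. So Theorem \ref{thm:adjoin}
applies to all the imaginary degrees with
\[
4-r^2<s^2+t^2-rst\le0.
\]
There are infinitely many of them, for instance the orbit of $(s,t)=(1,1)$
under $(s,t)\mapsto(t,rt-s)$.
\end{Eg}

\end{document}
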